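\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\sys}{{\rm sys}}
\newcommand{\id}{{\rm id}}
\newcommand{\el}{{\rm ell}}
\newcommand{\FR}{{\rm FillRad}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Foliations and volumes of leafwise balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

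\begin{abstract}
Let $M$ be a closed aspherical Riemannian $n$-manifold with a smooth foliation by $k$-dimensional leaves.
We show that the universal cover of some leaf has a point around which the ball of radius~$r$ has volume at least~$c_n r^k$, for every $r>0$.
This holds for all foliations of codimension one, and in any codimension in the absence of elliptic linear holonomy.
The constant depends only on~$n$, and no spin structure or transverse invariant measure is required.
The result is a nonsharp macroscopic counterpart of the theorems of Connes and Zhang on foliations with leaves of positive scalar curvature.
It follows from a collapsing theorem for foliations, which also yields filling radius and systolic inequalities in terms of the volume of leafwise balls.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold of positive scalar curvature has small balls of less than Euclidean volume, and this local condition restricts its topology.
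Some of the restrictions persist when the condition is only imposed along the leaves of a foliation.
Connes~\cite{Con} proved that the $\hat{A}$-genus of a closed oriented manifold vanishes if it carries a spin foliation with leaves of positive scalar curvature.
Zhang~\cite{Zha} obtained the same conclusion when the manifold, rather than the foliation, is spin.
He also established the foliated form of the Geroch conjecture; see~\cite{BH} for related results on enlargeable manifolds.

\begin{theorem}[Zhang~\cite{Zha}] \label{theo:zhang}
No foliation of a torus has a leafwise metric of positive scalar curvature.
\end{theorem}

In~\cite{GuthICM}, Guth proposes to look for macroscopic versions of theorems on scalar curvature, where infinitesimal balls are replaced with balls of a fixed radius in the universal cover.
The basic result of this kind is the following.

\begin{theorem}[Guth~\cite{Guth11}] \label{theo:guth}
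Let $M$ be a closed aspherical Riemannian $n$-manifold.
For every $r>0$, the universal cover of~$M$ contains a ball of radius~$r$ and volume at least~$\delta_n r^n$, where $\delta_n>0$ depends only on~$n$.
\end{theorem}

Gromov~\cite{Gro86} conjectured that $\delta_n$ can be taken to be the volume~$\omega_n$ of the Euclidean unit ball.
This was recently confirmed for the two-torus by Chodosh and Vikman~\cite{CV}.
Comparing the two theorems above raises the following question.

\begin{question} \label{quest}
Let $\F$ be a foliation of a closed aspherical Riemannian $n$-manifold with leaves of dimension $k \geq 1$.
Given $r>0$, does the universal cover of some leaf contain a ball of radius~$r$ and volume at least~$c_n r^k$?
\end{question}

The proofs of the results of Connes and Zhang rely on Dirac operators, and give no information on balls of a fixed radius.
On the macroscopic side, Braun and Sauer~\cite{BrS} work with laminated spaces, but these have a totally disconnected transversal with an invariant measure.
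Nor is it clear how to argue one leaf at a time.
Small balls force each leaf to have small Urysohn width~\cite{Guth17}, but Balitskiy and Berdnikov~\cite{BB} showed that the widths of the fibers of a map do not control the width of the total space in the way that dimension theory would suggest.
We are not aware of any earlier answer to Question~\ref{quest}.

\medskip

In this article, we give a positive answer for a large class of foliations, described by the following invariant.
All foliations are smooth, and their leaves carry the induced metric.

\begin{definition} \label{def:ell}
Let $\F$ be a foliation of a Riemannian manifold~$M$, with normal bundle $Q=TM/T\F$.
A linear automorphism of~$Q_x$ is \emph{elliptic} if it preserves some inner product and is different from~$\pm \id$.
We denote by $\el(\F) \in [0,\infty]$ the infimal length of a leafwise loop whose linear holonomy is elliptic.
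If there is no such loop, then $\el(\F)=\infty$ and we say that $\F$ has \emph{no elliptic holonomy}.
\end{definition}

\begin{example}
A foliation of codimension one never has elliptic holonomy.
The same goes for foliations with simply connected leaves, for foliations with trivial or unipotent linear holonomy, and for the weak stable foliations of Anosov flows.
\end{example}

\begin{theorem} \label{theo:asph}
Let $M$ be a closed aspherical Riemannian $n$-manifold and let $\F$ be a foliation of~$M$ with leaves of dimension $k \geq 1$ and no elliptic holonomy.
Then there exist a leaf~$L$ and a point $\tilde{x}_0$ in its universal cover~$\tilde{L}$ such that
\[
\vol(B_{\tilde{L}}(\tilde{x}_0,r)) \geq c_n \, r^k
\]
for every $r>0$, where $c_n>0$ depends only on~$n$.
\end{theorem}

In the terminology of~\cite{GuthICM}, the leaves cannot have macroscopic scalar curvature greater than~$C_n/r^2$ at any scale~$r$.
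Linear foliations of flat tori show that the exponent~$k$ is optimal.
Versions of the theorem for manifolds which are not aspherical are given in Corollary~\ref{coro:fill} and Corollary~\ref{coro:sys}.

Two limitations should be stated.
First, the constant~$c_n$ is smaller than the Euclidean one, so Theorem~\ref{theo:asph} does not imply Theorem~\ref{theo:zhang}.
Second, we do not settle Question~\ref{quest} for general foliations of codimension at least two with elliptic holonomy.
For these, our bounds hold only for radii up to~$\frac14 \el(\F)$.

\medskip

The natural way to approach Theorem~\ref{theo:asph} is to stretch the metric of~$M$ in the directions normal to~$\F$, in the hope that the balls of~$M$ become products of leafwise balls with Euclidean balls.
This fails because the holonomy distorts the transversals, which multiplies the volume of balls by a factor depending on the foliation.
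We remove the distortion as in Connes~\cite{Con}, by passing to the bundle~$\MM$ of all inner products on~$Q$.
The foliation lifts to~$\MM$, where its holonomy becomes almost isometric after a suitable stretching.
If the leafwise balls are small, then so are the balls of~$\MM$, and a large disk bundle in~$\MM$ can be covered by small sets with multiplicity at most~$\dim \MM$.
It remains to get rid of the dimensions that we have added.
For this, we use the radial section of the vertical bundle, which varies slowly along the leaves; this section also plays a central role in~\cite{Con} and~\cite{Zha}.
We show that the bundle and the section descend to the nerve of the covering.
The zero set of a generic perturbation of the section is then an $n$-manifold which maps onto~$M$ with degree one, and whose image in the nerve has dimension less than~$n$.

The outcome of this construction is recorded in the following definition.

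\begin{definition} \label{def:dom}
Let $\Omega$ be a compact connected $n$-dimensional submanifold, possibly with boundary, of a Riemannian $n$-manifold~$M$.
Let $\rho:\Omega \to (0,\infty)$ be a function.
We say that $\Omega$ is \emph{$\rho$-dominated} if there exist
\begin{enumerate}
\item a compact $n$-manifold~$Y$ and a smooth map $f:(Y,\partial Y) \to (\Omega,\partial \Omega)$ of degree one modulo~$2$ (if $\Omega$ is oriented, we require $Y$ to be oriented and $f$ to have degree one);
\item a finite open covering of~$Y$ of multiplicity at most~$n$, each member of which is sent by~$f$ into a closed ball $\bar{B}_M(x,\rho(x))$ with $x \in \Omega$.
\end{enumerate}
\end{definition}

Denote by $V_\F(x,r)$ the volume of the ball of radius~$r$, centered at a lift of~$x$, in the holonomy cover of the leaf through~$x$.
This is at most the volume of the corresponding ball in the universal cover of the leaf.
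Our general result reads as follows.

\begin{theorem} \label{theo:main}
Let $\F$ be a foliation of a complete Riemannian $n$-manifold~$M$ with leaves of dimension $k \geq 1$.
Let $\Omega \subseteq M$ be as in Definition~\ref{def:dom} and let $\rho:\Omega \to (0,\infty)$ be a continuous function with $4 \max \rho < \el(\F)$.
If $\Omega$ is not $\rho$-dominated, then there exists $x_0 \in \Omega$ such that
\[
V_\F(x_0,r) \geq c_n \, r^k
\]
for every $r \in [0,\rho(x_0)]$, where $c_n>0$ depends only on~$n$.
\end{theorem}

The covering of~$\MM$ comes from the following theorem.
It refines the width estimates of Guth~\cite{Guth17} and of Liokumovich, Lishak, Nabutovsky and Rotman~\cite{LLNR}, and is proved by the method of Papasoglu~\cite{Pap} and Nabutovsky~\cite{Nab}.
We state it in the only case that we need.

\begin{theorem}[Sabourau~{\cite[Theorem~1.7 and Proposition~2.1]{Sab}}] \label{theo:sab}
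For every $N \geq 1$, there exists $a_N>0$ with the following property.
Let $X$ be a compact connected Riemannian $N$-manifold, possibly with boundary and corners, endowed with its length metric.
Let $\rho:X \to (0,\infty)$ be continuous.
Then at least one of the following holds:
\begin{enumerate}
\item there exists $z \in X$ such that $\vol(B_X(z,r)) \geq a_N r^N$ for every $r \in [0,\rho(z)]$;
\item $X$ has a finite open covering of multiplicity at most~$N$, each member of which lies in a closed ball $\bar{B}_X(z,\rho(z))$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:adiabatic}, we estimate the volume of balls and the holonomy of short loops in~$\MM$.
Section~\ref{sec:dom} contains the descent to the nerve and the proof of Theorem~\ref{theo:main}.
The applications, including Theorem~\ref{theo:asph}, are derived in Section~\ref{sec:appl}.

\section{The Connes fibration and adiabatic limits} \label{sec:adiabatic}

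This section describes the geometry of the bundle of transverse inner products at a bounded scale, as the metric is stretched in the normal directions.
Throughout, $(M,g)$ is a complete Riemannian $n$-manifold and $\F$ is a foliation of dimension~$k$ and codimension $q=n-k \geq 1$.
The leaves of~$\F$ and their covers are complete.

\medskip

We will use the following standard consequence of the definition of holonomy; see~\cite[Chapter~2]{CC}.
Let $\hat{L}$ be the holonomy cover of a leaf and let $D \subseteq \hat{L}$ be a connected relatively compact open set.
Then there exist an open ball $T \subseteq \R^q$ centered at the origin and a local diffeomorphism
\begin{equation} \label{eq:box}
e: D \times T \to M
\end{equation}
which sends every slice $D \times \{t\}$ into a leaf and restricts to the covering projection on~$D \times \{0\}$.
The derivative of~$e$ in the variable~$t$ defines isomorphisms $A_u:\R^q \to Q_{e(u,0)}$.
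If $u,u' \in D$ lie over the same point, then $A_{u'} A_u^{-1}$ is the linear holonomy of the projection of any path from~$u$ to~$u'$.
We denote by~$g_t$ the leafwise metric pulled back to~$D \times \{t\}$.

\begin{lemma} \label{lem:usc}
The function $V_\F(x,r)$ is continuous in~$r$ and upper semicontinuous in~$x$.
\end{lemma}

\begin{proof}
The first claim holds because the metric spheres of a complete Riemannian manifold have measure zero.
For the second one, let $\hat{x} \in \hat{L}$ be a lift of~$x$ and take $D=B_{\hat{L}}(\hat{x},r+2)$ in~\eqref{eq:box}.
If $x_j \to x$, we can write $x_j=e(u_j,t_j)$ with $(u_j,t_j) \to (\hat{x},0)$.
The loops of~$D \times \{t_j\}$ are sent to loops with trivial holonomy.
Hence $e(\cdot,t_j)$ lifts to a local isometry from~$(D,g_{t_j})$ to the holonomy cover of the leaf through~$x_j$.
Since $g_{t_j} \to g_0$ uniformly on compact sets, the paths of length less than~$r$ issued from~$x_j$ lift to paths in $B_{\hat{L}}(\hat{x},r+o(1))$.
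Thus, $V_\F(x_j,r) \leq (1+o(1)) \, V_\F(x,r+o(1))$.
\end{proof}

Let $\PP$ be the space of inner products on~$\R^q$, with the ${\rm GL}_q(\R)$-invariant metric $\langle A,B \rangle_h = {\rm tr}(h^{-1}Ah^{-1}B)$.
This is a complete simply connected manifold of nonpositive curvature and dimension $d=q(q+1)/2$.

\begin{definition}
The \emph{Connes fibration} $\pi:\MM \to M$ is the bundle whose fiber~$\MM_x$ is the space of inner products on~$Q_x$.
Its total space has dimension $N=n+d$.
We denote by $V \subseteq T\MM$ the vertical bundle, with the metric~$g_V$ coming from~$\PP$.
\end{definition}

A foliated chart $(u,t)$ of~$M$ induces a chart $(u,t,h)$ of~$\MM$, with $h \in \PP$.
Under a change of charts, the new coordinate~$t$ depends only on the old one, and $h$ is transformed by an isometry of~$\PP$ depending only on~$t$.
Therefore, the sets on which $t$ and~$h$ are constant define a $k$-dimensional foliation~$\hat{\F}$ of~$\MM$.
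In the same way, the map~\eqref{eq:box} induces a local diffeomorphism
\[
\hat{e}:D \times T \times \PP \to \MM.
\]

In each chart, the Levi-Civita connection of~$\PP$ pulls back to a metric connection~$\nabla^0$ on~$V$.
These local connections agree in the directions tangent to~$\hat{\F}$.
Gluing them with a partition of unity, we obtain a metric connection~$\nabla$ on~$V$ which coincides with each~$\nabla^0$ along~$\hat{\F}$.

Fix a splitting $T\MM = T\hat{\F} \oplus H \oplus V$ with $d\pi(H)=T\F^\perp$.
At a point $h \in \MM_x$, the space~$H$ is identified with~$Q_x$, and so carries the inner product~$h$.
For $s \geq 1$, let $G_s$ be the metric on~$\MM$ for which the splitting is orthogonal and
\[
G_s = g|_{T\F} \oplus s^4 \, h \oplus s^2 \, g_V.
\]
On every compact subset of~$\MM$, the projection~$\pi$ does not increase lengths for $s$ large enough.

\begin{proposition} \label{prop:limit}
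Consider a sequence of parameters $s \to \infty$ and points $z_s \in \MM$ converging to a point~$z$ with $\pi(z)=x$.
\begin{enumerate}
\item For every $r>0$, we have
\[
\limsup_{s \to \infty} \, \vol_{G_s}(B_{G_s}(z_s,r)) \leq \omega_q \, \omega_d \, r^{q+d} \, V_\F(x,r).
\]
\item Let $0<r<\el(\F)$ and let $\gamma_s$ be loops based at~$z_s$ of $G_s$-length at most~$r$.
Then the holonomy of~$\nabla$ along~$\gamma_s$ converges to the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat{x} \in \hat{L}$ be a lift of~$x$ and take $D=B_{\hat{L}}(\hat{x},r+2)$ in~\eqref{eq:box}.
Write $z=\hat{e}(\hat{x},0,h_\infty)$ and $z_s=\hat{e}(u_s,t_s,h_s)$, with $(u_s,t_s,h_s) \to (\hat{x},0,h_\infty)$.
In these coordinates, the $H$-component of a vector $(\dot{u},\dot{t},\dot{h})$ is $(\alpha \dot{t},\dot{t},\beta \dot{t})$, where $\alpha$ and~$\beta$ are smooth fields of linear maps which do not depend on~$s$.
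Thus,
\begin{equation} \label{eq:Gs}
\hat{e}^*G_s = |\dot{u}-\alpha \dot{t}|_{g_t}^2 + s^4 \, |\dot{t}|_h^2 + s^2 \, |\dot{h}-\beta \dot{t}|_\PP^2.
\end{equation}
As this expression is triangular, the volume form of~$\hat{e}^*G_s$ is
\begin{equation} \label{eq:dvol}
s^{2q+d} \, d\vol_{g_t}(u) \, \sqrt{\det h} \, dt \, d\vol_\PP(h).
\end{equation}

Let $K$ be the product of $\bar{B}_{\hat{L}}(\hat{x},r+1)$, of a closed ball around~$0$ in~$T$, and of the closed unit ball around~$h_\infty$ in~$\PP$.
Consider a path of $G_s$-length at most~$r$ issued from~$z_s$, and lift it through~$\hat{e}$ starting at~$(u_s,t_s,h_s)$.
As long as the lift stays in the compact set~$K$, it follows from~\eqref{eq:Gs} that
\begin{equation} \label{eq:lengths}
\int |\dot{t}|_h \leq \frac{r}{s^2}, \qquad \int |\dot{h}|_\PP \leq \frac{r}{s}+\frac{Cr}{s^2}, \qquad \int |\dot{u}|_{g_t} \leq r+\frac{Cr}{s^2},
\end{equation}
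where $C$ does not depend on~$s$ or on the path.
In particular, $t$ and~$h$ stay within~$o(1)$ of $0$ and~$h_\infty$, and $u$ stays within $r+o(1)$ of~$\hat{x}$.
For $s$ large, the lift never reaches~$\partial K$, so the whole path lifts.
The endpoint of the lift lies in the set defined by
\[
d(u,\hat{x}) \leq r+o(1), \quad |t-t_s|_{h_\infty} \leq (1+o(1)) \frac{r}{s^2}, \quad d(h,h_s) \leq (1+o(1)) \frac{r}{s}.
\]
The image of this set under~$\hat{e}$ contains $B_{G_s}(z_s,r)$.
By~\eqref{eq:dvol}, its volume converges to $\omega_q \, \omega_d \, r^{q+d} \, V_\F(x,r)$.
This proves~(1).

\medskip

For~(2), it is enough to show that every subsequence has a further subsequence along which the holonomy converges to the identity.
Lift~$\gamma_s$ as above.
We can assume that the endpoints of the lifts converge to $(u',0,h_\infty)$, where $d(u',\hat{x}) \leq r$.
Since $\gamma_s$ is a loop, we have
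\[
\hat{e}(u',0,h_\infty)=z=\hat{e}(\hat{x},0,h_\infty).
\]
Hence a minimizing segment from~$\hat{x}$ to~$u'$ projects to a leafwise loop of length at most~$r$, whose linear holonomy $A=A_{u'}A_{\hat{x}}^{-1}$ preserves the inner product~$z$.
Since $r<\el(\F)$, we have $A=\pm \id$.
Therefore, the maps $\hat{e}(u',0,\cdot)$ and $\hat{e}(\hat{x},0,\cdot)$ from~$\PP$ to~$\MM_x$ are equal.

The difference $\nabla-\nabla^0$ is bounded on~$K$ and vanishes in the $u$-directions.
By~\eqref{eq:lengths}, the parallel transports of $\nabla$ and~$\nabla^0$ along the lift of~$\gamma_s$ differ by~$O(1/s)$.
The second one is the parallel transport in~$\PP$ along a path of length~$O(1/s)$ issued from~$h_s$, so it converges to the identity of~$T_{h_\infty}\PP$.
Since $d\hat{e}$ identifies this space with~$V_z$ in the same way at~$\hat{x}$ and at~$u'$, the claim follows.
\end{proof}

The metric~$g$ induces an inner product on~$Q$, that is, a section~$h_0$ of~$\MM$.
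Given $\Omega \subseteq M$ as in Definition~\ref{def:dom} and $S>0$, consider the disk bundle
\[
X = \{ h \in \MM_x \mid x \in \Omega, \ d(h,h_0(x)) \leq S \}.
\]
This is a compact connected $N$-manifold with corners.
We denote by~$\partial_v X$ the union of the boundary spheres of its fibers.
The \emph{radial section} of~$V$ over~$X$ is
\[
\sigma(h) = -\frac{1}{S} \, \exp_h^{-1}(h_0(x)),
\]
where the exponential map is that of the fiber~$\MM_x$.
We have $|\sigma| \leq 1$, and $\sigma$ is the outward unit normal to the fibers of~$X$ along~$\partial_v X$.
Here and below, the norm on~$V$ is the one given by~$g_V$.

\begin{lemma} \label{lem:slow}
Let $\varepsilon>0$ and $0<4R<\el(\F)$.
There exists $S>0$ such that, for every $s$ large enough, the following holds on~$(X,G_s)$:
\begin{enumerate}
\item the holonomy of~$\nabla$ along every loop of length at most~$4R$ is within~$\varepsilon$ of the identity;
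\item if $P$ is the parallel transport along a path from~$z'$ to~$z$ of length at most~$R$, then $|P\sigma(z')-\sigma(z)| \leq 2\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every value of~$S$, the first property follows from Proposition~\ref{prop:limit}(2) and the compactness of~$X$.

In a foliated chart, $h_0$ is a map to~$\PP$.
The norm of its derivative along the leaves does not depend on the chart.
Let $a$ be the maximum of this norm over~$\Omega$.
Along a leaf of~$\hat{\F}$, the coordinate~$h$ is constant and $\nabla$ is the ordinary derivative.
Moreover, $\exp_h^{-1}$ is $1$-Lipschitz because $\PP$ has nonpositive curvature.
Hence $|\nabla_\xi \sigma| \leq \frac{a}{S} \, |\xi|_{G_s}$ for $\xi \in T\hat{\F}$.
Fix $S \geq \max \{ 1, aR/\varepsilon \}$.
By compactness of~$X$, there is a constant~$C$ such that $|\nabla_\xi \sigma| \leq \frac{C}{s} \, |\xi|_{G_s}$ for $\xi \in H \oplus V$.
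Integrating along the path, we obtain $|P\sigma(z')-\sigma(z)| \leq \varepsilon+CR/s$.
\end{proof}

\section{Nerves and domination} \label{sec:dom}

We now show that a covering of~$X$ by small sets gives rise to a domination of~$\Omega$, and we deduce Theorem~\ref{theo:main}.
The transfer of an almost flat bundle to a nerve by means of an approximate projection is a classical device; compare~\cite{CGM}.
We give the details, since the estimates must not depend on the number of sets in the covering.

\begin{proposition} \label{prop:descent}
Suppose that $(X,G_s)$ satisfies the two properties of Lemma~\ref{lem:slow} with $\varepsilon=\frac{1}{100}$.
Let $\{U_i\}_{i \in I}$ be a finite open covering of~$X$ of multiplicity at most~$N$, with $U_i$ contained in an open ball~$B_X(z_i,R)$.
Then there exists a compact $n$-dimensional submanifold $Y \subseteq X$ such that
\begin{enumerate}
\item the map $\pi:(Y,\partial Y) \to (\Omega,\partial \Omega)$ has degree one, in the sense of Definition~\ref{def:dom};
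\item the covering $\{ U_i \cap Y \}$ of~$Y$ has a finite open refinement of multiplicity at most~$n$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proof has three steps.

\medskip

\noindent \underline{\it Step 1. Local trivializations.}
Write $V_i=V_{z_i}$.
Near every point of~$U_i$, we can choose a smooth family of paths of length less than~$R$ ending at~$z_i$.
Parallel transport along these paths gives a smooth local family of isometries $V_z \to V_i$.
Any two transports from~$z$ to~$z_i$ along paths of length less than~$R$ are $\varepsilon$-close.
Average the local families with a partition of unity and take the orthogonal part of the polar decomposition.
This produces isometries
\[
\tau_i(z):V_z \to V_i,
\]
depending smoothly on $z \in U_i$, which are within~$2\varepsilon$ of every such transport.
By Lemma~\ref{lem:slow}(2), we have
\begin{equation} \label{eq:sigma}
|\tau_i(z)\sigma(z)-\sigma(z_i)| \leq 4\varepsilon.
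\end{equation}

If $U_i \cap U_j$ is nonempty, choose a point $z_{ij}=z_{ji}$ in it and set $g_{ij}=\tau_i(z_{ij})\tau_j(z_{ij})^*$.
Otherwise, set $g_{ij}=0$.
Note that $g_{ji}=g_{ij}^*$.
For $z \in U_i \cap U_j$, the map $\tau_i(z)\tau_j(z)^*$ is within~$4\varepsilon$ of the transport along a path of length less than~$2R$ from~$z_j$ to~$z_i$.
Two such transports are $\varepsilon$-close by Lemma~\ref{lem:slow}(1).
Therefore,
\begin{equation} \label{eq:gij}
\| \tau_i(z)\tau_j(z)^*-g_{ij} \| \leq 9\varepsilon.
\end{equation}

\medskip

\noindent \underline{\it Step 2. Descent to the nerve.}
We realize the nerve of the covering as the spherical complex
\[
\NN = \Big\{ \psi \in [0,1]^I \ \Big| \ \sum_i \psi_i^2=1 \mbox{ and } \bigcap_{\psi_i>0} U_i \neq \emptyset \Big\}.
\]
Its dimension is at most~$N-1$.
Let $\Psi=(\Psi_i):X \to \NN$ be given by smooth nonnegative functions with $\Psi_i$ supported in~$U_i$ and $\sum \Psi_i^2=1$.

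Let $E=\bigoplus_i V_i$.
For $\psi \in \NN$, define a self-adjoint operator on~$E$ and a vector of~$E$ by
\[
p(\psi)=(\psi_i \psi_j \, g_{ij})_{i,j}, \qquad b(\psi)=(\psi_i \, \sigma(z_i))_i.
\]
Take any point~$z$ lying in all the sets~$U_i$ with $\psi_i>0$, and consider the isometric embedding $\iota:V_z \to E$ given by $\iota(v)=(\psi_i \, \tau_i(z)v)_i$.
By~\eqref{eq:gij} and the Cauchy--Schwarz inequality, every $v=(v_i) \in E$ satisfies
\[
|\langle (p(\psi)-\iota\iota^*)v,v \rangle| \leq 9\varepsilon \Big( \sum_i \psi_i |v_i| \Big)^2 \leq 9\varepsilon \, |v|^2.
\]
Thus, $p(\psi)$ is within~$9\varepsilon$ of the orthogonal projection~$\iota\iota^*$, which has rank~$d$.
Let $\Pi(\psi)$ be the spectral projection of~$p(\psi)$ corresponding to the eigenvalues greater than~$\frac12$.
It has rank~$d$, does not depend on~$z$, and is a smooth function of~$\psi$ in a neighborhood of~$\NN$ in~$\R^I$.
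Using also~\eqref{eq:sigma}, we have
\begin{equation} \label{eq:close}
\| \Pi(\psi)-\iota\iota^* \| \leq 18\varepsilon, \qquad |b(\psi)-\iota\sigma(z)| \leq 4\varepsilon.
\end{equation}
The images of the projections~$\Pi(\psi)$ form a vector bundle~$V'$ of rank~$d$ over~$\NN$.
By the first inequality, $\iota^*$ restricts to an isomorphism from~$V'_\psi$ onto~$V_z$.

Denote by~$\iota_z$ the embedding associated to $z \in X$ and $\psi=\Psi(z)$.
It depends smoothly on~$z$.
For $w \in E$ with $|w|<\varepsilon$, we define sections of~$V'$ and~$V$ by
\[
\sigma'_w(\psi)=\Pi(\psi)(b(\psi)+w), \qquad \sigma_w(z)=\iota_z^* \, \sigma'_w(\Psi(z)).
\]
Their zero sets $Z \subseteq \NN$ and $Y \subseteq X$ satisfy $Y=\Psi^{-1}(Z)$.
Since $|b| \leq 1$, the inequalities~\eqref{eq:close} yield
\begin{equation} \label{eq:perturb}
|\sigma_w-\sigma| \leq 18\varepsilon(1+\varepsilon)+5\varepsilon<1.
\end{equation}
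In particular, $Y$ is disjoint from~$\partial_v X$.

\medskip

\noindent \underline{\it Step 3. General position.}
The affine maps $w \mapsto \sigma'_w(\psi)$ and $w \mapsto \sigma_w(z)$ are submersions.
By the parametric transversality theorem, we can choose~$w$ so that $\sigma'_w$ is transverse to the zero section over every open face of~$\NN$, and $\sigma_w$ is transverse to the zero section over~$X$ and over $X \cap \pi^{-1}(\partial \Omega)$.
Then $Y$ is a compact manifold of dimension $N-d=n$, with boundary $Y \cap \pi^{-1}(\partial \Omega)$.

The compact set~$Z$ is a finite union of manifolds of dimension at most $N-1-d=n-1$.
By the countable sum theorem~\cite{Eng}, its covering dimension is at most~$n-1$.
Hence the covering of~$Z$ by the open sets $\{ \psi_i>0 \}$ has a finite open refinement of multiplicity at most~$n$.
Pulling this refinement back by~$\Psi$ proves~(2).

Finally, let $x$ be a regular value of~$\pi|_Y$ in the interior of~$\Omega$.
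Its preimages are the zeros of the vector field~$\sigma_w$ on the disk $X \cap \MM_x$, and these zeros are nondegenerate.
By~\eqref{eq:perturb}, this vector field points outward along the boundary of the disk.
The sum of the indices of its zeros is therefore equal to one, and $\pi|_Y$ has degree one modulo~$2$.
If $\Omega$ is oriented, we orient~$Y$ by means of the isomorphisms $TY \oplus V \simeq TX|_Y \simeq \pi^*T\Omega \oplus V$, the first of which is given by the derivative of~$\sigma_w$.
The local degree of~$\pi|_Y$ at a zero is then the index of this zero.
This proves~(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
If $q=0$, the result follows from Theorem~\ref{theo:sab} applied to~$\Omega$, taking $Y=\Omega$ in Definition~\ref{def:dom}.
Assume that $q \geq 1$.
Fix $R>\max \rho$ with $4R<\el(\F)$, and let $X$ be the disk bundle given by Lemma~\ref{lem:slow} for $\varepsilon=\frac{1}{100}$.
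Take $s$ large enough for the conclusions of that lemma to hold and for~$\pi$ not to increase lengths on~$X$.
We apply Theorem~\ref{theo:sab} to~$(X,G_s)$ and to the function~$\rho \circ \pi$.

Suppose that the second alternative holds, with a covering by sets $U_i \subseteq \bar{B}_X(z_i,\rho(x_i))$, where $x_i=\pi(z_i)$.
Then $\pi(U_i) \subseteq \bar{B}_M(x_i,\rho(x_i))$, and Proposition~\ref{prop:descent} shows that $\Omega$ is $\rho$-dominated.
This contradicts our assumption.

Thus, for every large~$s$, there exists $z_s \in X$ such that
\[
\vol_{G_s}(B_X(z_s,r)) \geq a_N \, r^N
\]
for every $r \leq \rho(\pi(z_s))$.
Along a subsequence, $z_s$ converges to a point lying over some $x_0 \in \Omega$.
The balls of~$X$ are contained in the corresponding balls of~$\MM$, and $N=k+q+d$.
By Proposition~\ref{prop:limit}(1) and the continuity of~$\rho$, we obtain
\[
V_\F(x_0,r) \geq \frac{a_{n+d}}{\omega_q \, \omega_d} \, r^k
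\]
for every $r<\rho(x_0)$, and hence also for $r=\rho(x_0)$.
We define~$c_n$ as the minimum of these constants over $q \in \{0,\dots,n-1\}$.
\end{proof}

\begin{remark}
The assumption on~$\el(\F)$ only serves to make the vertical bundle descend to the nerve.
It can be dropped when $Q$ has a holonomy invariant inner product~$h$, that is, for Riemannian foliations.
In this case, we apply Theorem~\ref{theo:sab} directly to~$\Omega$ with the metrics $g|_{T\F} \oplus s^4 h$.
The proof of Proposition~\ref{prop:limit}(1) goes through with $d=0$, and we can take $Y=\Omega$.
\end{remark}

\section{Filling radius and aspherical manifolds} \label{sec:appl}

To apply Theorem~\ref{theo:main}, we need topological obstructions to domination.
They come from the fact that the nerve of the covering in Definition~\ref{def:dom} has dimension at most~$n-1$.
The arguments follow those of Gromov~\cite{Gro83}, applied to the map $f:Y \to \Omega$ instead of the identity.

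\medskip

Let $M$ be a closed connected Riemannian $n$-manifold, embedded in~$L^\infty(M)$ by the Kuratowski map $\kappa(x)=d(x,\cdot)$.
Its \emph{filling radius}~$\FR(M)$ is the infimum of the numbers~$R$ such that the fundamental class of~$M$ vanishes in the homology of the $R$-neighborhood of~$\kappa(M)$.
We use integer coefficients if $M$ is oriented, and coefficients in~$\Z/2$ otherwise.

\begin{corollary} \label{coro:fill}
Let $\F$ be any foliation of~$M$ with leaves of dimension $k \geq 1$.
Then there exists $x_0 \in M$ such that $V_\F(x_0,r) \geq c_n \, r^k$ for every
\[
0 \leq r \leq \min \left\{ \FR(M), \tfrac14 \, \el(\F) \right\}.
\]
\end{corollary}

\begin{proof}
Suppose that $M$ is $R$-dominated for some constant~$R$, with a map $f:Y \to M$ and a covering~$\{W_j\}$ such that $f(W_j) \subseteq \bar{B}(x_j,R)$.
Let $\Phi$ be the map from~$Y$ to the nerve of~$\{W_j\}$ given by a partition of unity.
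Let $\Theta$ be the map from the nerve to~$L^\infty(M)$ which sends the $j$-th vertex to~$\kappa(x_j)$ and is affine on each simplex.
If $y$ lies in all the sets~$W_j$ indexed by a simplex, then $\Theta$ sends this simplex into the closed $R$-ball around~$\kappa(f(y))$.
Thus, the image of~$\Theta$ and the linear homotopy between $\kappa \circ f$ and~$\Theta \circ \Phi$ both lie within distance~$R$ of~$\kappa(M)$.
The nerve has no homology in degree~$n$ and $f$ has degree one, so $\FR(M) \leq R$.

Consequently, Theorem~\ref{theo:main} applies to every constant $R>0$ less than the minimum in the statement, and provides a point~$x_R$.
Let $x_0$ be an accumulation point of the points~$x_R$ as $R$ tends to this minimum.
We conclude by Lemma~\ref{lem:usc}.
\end{proof}

The manifold~$M$ is \emph{essential} if its fundamental class has nonzero image in the homology of~$K(\pi_1(M),1)$, with the same coefficients as above.
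Denote by~$\sys(x)$ the length of the shortest noncontractible loop of~$M$ based at~$x$.
This is a continuous function of~$x$.
The next corollary is a systolic inequality which only involves the volume along the leaves.

\begin{corollary} \label{coro:sys}
Suppose that $M$ is essential and that $\F$ has leaves of dimension $k \geq 1$ and no elliptic holonomy.
Then there exists $x_0 \in M$ such that $V_\F(x_0,r) \geq c_n \, r^k$ for every $r \in [0,\frac13 \sys(x_0)]$.
\end{corollary}

\begin{proof}
By Theorem~\ref{theo:main}, it is enough to show that $M$ is not $\frac13 \sys$-dominated.
Otherwise, take $f:Y \to M$ and~$\{W_j\}$ as in Definition~\ref{def:dom}.
Passing to a finite covering by connected components, we can assume that the sets~$W_j$ are connected.
A loop in $\bar{B}(x,\frac13 \sys(x))$ is homotopic in~$M$ to a product of loops based at~$x$ of length less than~$\sys(x)$, and so is contractible.

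Let $\Gamma=\pi_1(M)$ and let $\hat{Y} \to Y$ be the pullback of the universal cover of~$M$.
By the previous observation, this cover is trivial over each~$W_j$.
The lifts of the sets~$W_j$ form a $\Gamma$-invariant covering of~$\hat{Y}$.
Its nerve has dimension at most~$n-1$, and $\Gamma$ acts freely on it.
A partition of unity on~$Y$ gives an equivariant map from~$\hat{Y}$ to this nerve.
It follows that the composite $Y \to M \to K(\Gamma,1)$ factors up to homotopy through the quotient of the nerve by~$\Gamma$.
Hence it sends the fundamental class of~$Y$ to zero.
Since $f$ has degree one, $M$ is not essential.
\end{proof}

We can now derive our first theorem.

\begin{proof}[Proof of Theorem~\ref{theo:asph}]
The lift~$\tilde{\F}$ of~$\F$ to the universal cover~$\tilde{M}$ has no elliptic holonomy, since its leafwise loops project to loops with the same linear holonomy.
Fix $R>0$ and a point $o \in \tilde{M}$.
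We claim that a compact connected domain $\Omega \subseteq \tilde{M}$ containing a large enough ball around~$o$ is not $R$-dominated.

Otherwise, take $f:Y \to \Omega$ and~$\{W_j\}$ with $f(W_j) \subseteq \bar{B}(x_j,R)$, and let $\Phi:Y \to \NN$ be a map to the nerve of this covering.
Since $\tilde{M}$ is contractible with a cocompact group of isometries, every ball is contractible inside a concentric ball whose radius depends only on the original radius.
Proceeding skeleton by skeleton, we can therefore construct a map $\Theta:\NN \to \tilde{M}$ sending the $j$-th vertex to~$x_j$, and a homotopy between~$f$ and~$\Theta \circ \Phi$.
The images of the simplices of~$\NN$ and the tracks of the homotopy have diameter at most~$R'$, where $R'$ depends only on~$R$ and~$M$.

Let $\NN_0$ be the smallest subcomplex of~$\NN$ containing~$\Phi(\partial Y)$.
If $d(o,\partial \Omega)>2R'$, then $\Theta(\NN_0)$ avoids~$o$, and so does the homotopy restricted to~$\partial Y$.
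Thus, the homomorphism
\[
f_*:H_n(Y,\partial Y;\Z/2) \to H_n(\tilde{M},\tilde{M} \setminus \{o\};\Z/2)
\]
factors through $H_n(\NN,\NN_0;\Z/2)=0$.
This is impossible for a map of odd degree, which proves the claim.

By Theorem~\ref{theo:main}, there exists $x_R \in \tilde{M}$ such that $V_{\tilde{\F}}(x_R,r) \geq c_n \, r^k$ for every $r \leq R$.
Using deck transformations, we can assume that the points~$x_R$ stay in a compact set, and so accumulate at some point~$x_0$ as $R \to \infty$.
By Lemma~\ref{lem:usc}, we have $V_{\tilde{\F}}(x_0,r) \geq c_n \, r^k$ for every $r>0$.
Let $L$ be the leaf of~$\F$ through the projection of~$x_0$.
Its universal cover~$\tilde{L}$ covers the holonomy cover of the leaf of~$\tilde{\F}$ through~$x_0$.
A Riemannian covering maps balls onto balls of the same radius without increasing volume, so the same lower bound holds in~$\tilde{L}$.
\end{proof}

\end{document}
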